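\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\one}{\mathbf{1}}

\title{Nearly Quadratic Query Lower Bounds for Subgraph Isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a graph $H$ on $n$ vertices, let $f_H$ be the problem of deciding whether an $n$-vertex graph has a subgraph isomorphic to $H$. Kulkarni and Podder proved that $Q(f_H)=\Omega(\sqrt{\alpha_H\cdot n})$, where $Q$ is the quantum query complexity and $\alpha_H$ the independence number. This was later raised to $\Omega(n)$, and recently beyond $n$ for many patterns of constant size. We prove that
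\[Q(f_H)\ \ge\ n^{2-O(1/d)}/k^{O(1)}\]
whenever $H$ has $k$ non-isolated vertices and degeneracy $d$. Hence the query exponent of a fixed clique $K_k$ is $2-\Theta(1/k)$, where the best lower bound was $2-O(1/\sqrt k)$. The exponent of every fixed bipartite graph is $2-\Theta(1/d)$.

For large patterns we show that $Q(f_H)\ge n^2/(\log n)^{O(1)}$ for almost every $n$-vertex $H$, and that detecting $K_k$ takes $\Theta(n^2)$ quantum queries for every $k$ between a fixed power of $\log n$ and $n/2$.

Finally, the randomized query complexity of $f_H$ is $\Omega(n^2/\log^3 n)$ for every $H$ with an edge. The previous bound was $\Omega(n^{3/2})$. This proves the randomized Aanderaa--Karp--Rosenberg conjecture for Subgraph Isomorphism up to a polylogarithmic factor.
\end{abstract}

{\bf keywords:} Quantum Query Complexity, Randomized Query Complexity, Subgraph Isomorphism, Planted Clique.

\section{Introduction}

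\subsection{Classical and Quantum Query Complexity}
A query algorithm for a Boolean function $f$ pays only for the input bits it reads. We write $R(f)$ for the least worst-case cost of a randomized algorithm that is correct with probability at least $2/3$ on each input. A quantum algorithm alternates fixed unitaries with the query operator
\[O_x=I-2\sum_e x_eP_e,\]
where the $P_e$ are mutually orthogonal projections, one for each input bit, and ends with a measurement. The corresponding cost is $Q(f)$.

\subsection{Subgraph Isomorphism Problem}
Throughout, $H$ is a graph with at least one edge, padded with isolated vertices to have $n$ vertices. The input is the adjacency matrix of an $n$-vertex graph $G$, and $f_H(G)=1$ when $G$ has a subgraph, induced or not, isomorphic to $H$. Similarly $f_{[H]}(G)=1$ when there is a homomorphism from $H$ to $G$. We call $H$ \emph{fixed} if its non-isolated part does not depend on $n$. The \emph{degeneracy} of $H$ is the largest minimum degree of a subgraph of $H$. We write $\alpha_H$, $\chi_H$ and $d_{avg}(H)$ for the independence number, chromatic number and average degree.

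\subsection{Related Work}
Kulkarni and Podder \cite{kp} proved $Q(f_H)=\Omega(\sqrt{\alpha_H\cdot n})$ and deduced $Q(f_H)=\Omega(n^{3/4})$. Aaronson, Ben-David, Kothari, Rao and Tal \cite{abkrt} superseded both bounds by proving $\Omega(n)$ for all non-trivial monotone graph properties. This is tight for $H=K_n$, so any further improvement must depend on $H$.

The first superlinear bounds for fixed $H$ are due to Gilani and Zhou \cite{gz}, who built on a method of Belovs \cite{belovs}. They obtained the exponent $2-O(1/\sqrt k)$ for $K_k$ and $K_{k,k}$, and $2-O(\sqrt{\log\log\chi_H/\chi_H})$ for connected $H$. Any fixed pattern on $k\ge3$ vertices can be detected with $O(n^{2-2/k})$ queries \cite{lms,zhu}, and closing the gap between $1/\sqrt k$ and $1/k$ is posed as an open problem in \cite{gz}. Superlinear bounds have since been found for the triangle \cite{cgz}, the four-cycle \cite{lee}, and all fixed $2$-connected graphs \cite{senge}.

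In the randomized setting the conjectured answer is $\Omega(n^2)$ for every non-trivial monotone graph property. Gr\"oger \cite{groger} proved $\Omega(n^{3/2})$ for zero-error algorithms computing $f_H$. Sun and Wang \cite{sw} recently proved $\Omega(n^{3/2})$ with bounded error for all such properties. Question~1 of \cite{kp} asks whether $R(f_H)$ is (a) $\Omega(\alpha_Hn)$, (b) $\Omega(n^2/d_{avg}(H))$, and (c) $\Omega(n^2/\chi_H)$.

Our quantum proofs borrow three ideas. Cutting off a planted computation at a threshold of knowledge comes from \cite{belovs}. Measuring this knowledge by a matching comes from \cite{gz}. Extrapolation maps that almost commute with queries appear in \cite{cgz}. The difference lies in the host graph. In \cite{gz} it is so sparse that a small matching nearly determines the planted copy. We plant in an ordinary random graph. We use the Fourier basis only for the edges that can belong to the matching, and give the algorithm all other edges for free. A second moment argument shows that the matching stays hidden even then.

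Our randomized proof hides a pattern by a random relabelling, as in \cite{king,sw}, and uses the restriction to universal vertices from \cite{kp}. The new steps are to cover the pattern with random edges and to prune it in blocks, so that the pruning leaks only a constant number of bits per block.

\subsection{Our Results}
\begin{theorem}\label{thm:main}
If $H$ has $k$ non-isolated vertices and degeneracy $d$, then
\[Q(f_H)\ \ge\ \frac{n^{2-1000/d}}{4k^{252}}.\]
\end{theorem}
Here $k$ and $d$ may grow with $n$. We have not optimized the constants, and the bounds cited above remain better when $d$ is small.

\begin{corollary}\label{cor:fixed}
Let $H$ be fixed.
\begin{enumerate}
\item If $H=K_k$ with $k\ge3$, then $Q(f_H)$ is $\Omega(n^{2-1000/(k-1)})$ and $O(n^{2-2/k})$.
\item If $H$ is bipartite with degeneracy $d$, then $Q(f_H)$ is $\Omega(n^{2-1000/d})$ and $O(n^{2-1/(8d)})$.
\item Both $Q(f_H)$ and $Q(f_{[H]})$ are $\Omega(n^{2-1000/(\chi_H-1)})$.
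\end{enumerate}
\end{corollary}

The next two theorems treat patterns that are too large for Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:random}
For all but an $o(1)$ fraction of the graphs $H$ on $n$ labelled vertices,
\[Q(f_H)\ge n^2/(\log n)^{O(1)}.\]
\end{theorem}

\begin{theorem}\label{thm:clique}
There is a constant $c$ such that $Q(f_{K_k})=\Theta(n^2)$ whenever $(\log n)^c\le k\le n/2$.
\end{theorem}

For randomized algorithms we need no assumption on $H$.

\begin{theorem}\label{thm:rand}
For any $H$,
\[R(f_H)=\Omega\left(\frac{n^2}{\min\{\log^3n,\ 1+d_{avg}(H)\}}\right).\]
\end{theorem}
This answers Question~1(b) of \cite{kp} for $d_{avg}(H)=\Omega(1)$, the only range in which it can hold. It answers 1(a) and 1(c) up to a factor $\log^3n$.

\subsection*{Organization}
Section~\ref{sec:prelim} collects notation and known results. Section~\ref{sec:small} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:fixed}. Sections~\ref{sec:random} and~\ref{sec:clique} prove Theorems~\ref{thm:random} and~\ref{thm:clique}. Section~\ref{sec:rand} proves Theorem~\ref{thm:rand} and is independent of the quantum sections. Section~\ref{sec:open} lists what remains open.

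\section{Preliminaries}\label{sec:prelim}
We write $[n]=\{1,\dots,n\}$ and $\log=\log_2$.

\begin{lemma}[Paturi \cite{paturi}]\label{lem:paturi}
A real polynomial that is within $0.4$ of $\one[\,\sum_i\xi_i\ge w/2\,]$ at every $\xi\in\{0,1\}^w$ has degree $\Omega(w)$.
\end{lemma}

\begin{lemma}[Composition \cite{lmrss}]\label{lem:comp}
For Boolean functions $g$ and $h$, the block composition satisfies $Q(g\circ h)=\Theta(Q(g)Q(h))$.
\end{lemma}

\begin{lemma}[Tribes \cite{jks}]\label{lem:tribes}
$R(\mathrm{OR}_a\circ\mathrm{AND}_a)=\Omega(a^2)$.
\end{lemma}

\begin{lemma}[Sensitive blocks]\label{lem:block}
If flipping a set $B$ of bits of $x$ changes $f(x)$, then a bounded-error randomized algorithm run on $x$ queries a bit of $B$ with probability at least $1/3$.
\end{lemma}
The last lemma holds because the runs on the two inputs, with the same coins, agree until $B$ is queried.

Now let the bits of $x$ be independent, each equal to $1$ with probability $q$. For a vector-valued function $\phi$ put $\|\phi\|^2=\Ex_x|\phi(x)|^2$. The functions $\prod_{e\in S}(x_e-q)/\sqrt{q(1-q)}$ form an orthonormal basis, and $\hat\phi(S)$ denotes the coefficient of $\phi$ at $S$. Let $\psi_t(x)$ be the state of a $T$-query quantum algorithm after $t$ queries and the unitary that follows them. It is a unit vector whose entries have degree at most $t$ in $x$ \cite{bbcmw}. So $|\hat\psi_t(S)|^2$ is a probability distribution on sets of size at most $T$.

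Given values $\xi_e\in\{0,1\}$, let the operator $\sF_e$ fix $x_e$ to $\xi_e$, let $\sE_e$ average over $x_e$, and put $\sD_e=\sF_e-\sE_e$. Thus
\begin{equation}\label{eq:D}
\sD_e\phi=(\xi_e-q)\,(\phi|_{x_e=1}-\phi|_{x_e=0}).
\end{equation}
Operators on different bits commute, and a set in the subscript denotes a product. Each $\sE_e$ is a contraction. If all $\xi_e=1$, or if $q\le1/2$, then Parseval's identity gives
\begin{equation}\label{eq:parseval}
\|\sD_A\phi\|^2\le q^{-|A|}\sum_{S\supseteq A}|\hat\phi(S)|^2 .
\end{equation}

\section{Subgraph Isomorphism for Small Patterns}\label{sec:small}

We prove three lemmas and then deduce Theorem~\ref{thm:main}. The first is a form of the threshold decomposition of \cite{belovs,gz}.

For a set $C$ of bits we have $\sF_C=\sum_{A\subseteq C}\sD_A\sE_{C\setminus A}$. Given a family $\mathcal L$ of subsets of $C$ with $\emptyset\in\mathcal L$, and $e\in C$, define
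\[\Pi=\sum_{A\in\mathcal L}\sD_A\sE_{C\setminus A},\qquad
\Lambda_e=\sum_{A\subseteq C\setminus\{e\}}\big(\one[A\in\mathcal L]-\one[A+e\in\mathcal L]\big)\,\sD_A\sE_{C\setminus(A+e)},\]
where $A+e=A\cup\{e\}$.

\begin{lemma}[Truncation]\label{lem:trunc}
$\displaystyle\|\sF_C\psi_T-\Pi\psi_T\|\le2\sum_{t<T}\sum_{e\in C}\|\Lambda_e\psi_t\|$.
\end{lemma}
\begin{proof}
Let $O'$ be the query operator $O$ with the bits in $C$ replaced by $\xi$. The states $\sF_C\psi_t$ evolve by $O'$ and the fixed unitaries. All of these preserve the norm and commute with $\Pi$. Since $\psi_0$ is constant, $\sF_C\psi_0=\Pi\psi_0$. By telescoping, the left side is at most $\sum_{t<T}\|\Pi(O-O')\psi_t\|$.

Now $(O-O')\psi_t=2\sum_{e\in C}\phi_e$, where $\phi_e=(\xi_e-x_e)P_e\psi_t$. As $\sF_e\phi_e=0$, we have $\sD_e\phi_e=-\sE_e\phi_e$. Therefore
\[\Pi\phi_e=\Lambda_e\sE_e\phi_e=\sE_e\big[(\xi_e-x_e)P_e\Lambda_e\psi_t\big],\]
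which has norm at most $\|\Lambda_e\psi_t\|$.
\end{proof}

The second lemma is combinatorial. Fix a graph and $0<p<1$. Call a vertex set $U$ \emph{typical} for a set $V$ of $\nu$ vertices if $U$ has between $\frac12\nu p^{|U|}$ and $\frac32\nu p^{|U|}$ common neighbors in $V$.

\begin{lemma}[Spreading]\label{lem:spread}
Let $V_1,V_2$ be sets of $\nu$ vertices. Let $(U_1,U_2)$ be a random pair of vertex sets with $|U_1\cup U_2|\le b$, where $p^{2b}\ge1/\nu$. Suppose that
\begin{itemize}
\item[(a)] for $i=1,2$, the union of any two possible values of $U_i$, equal or not, is typical for $V_i$;
\item[(b)] any $12$ given vertices all lie in $U_1\cup U_2$ with probability at most $1/(\nu b^{12})$.
\end{itemize}
Given $(U_1,U_2)$, choose independently for $i=1,2$ a uniform common neighbor $u_i\in V_i$ of $U_i$. Then for every set $S$ of pairs,
\[\Pr[(u_1,u_2)\in S]\le 9p^{-11}\sqrt{|S|}/\nu .\]
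\end{lemma}
\begin{proof}
Take an independent second sample, marked by primes, and put $X=|(U_1\cup U_2)\cap(U_1'\cup U_2')|$. Given the four sets, (a) shows that $u_i=u_i'$ has probability at most
\[\frac{\frac32\nu p^{|U_i\cup U_i'|}}{\frac14\nu^2p^{|U_i|+|U_i'|}}\le\frac{6p^{-X}}{\nu}.\]
By (b), $\Pr[X\ge12]\le1/\nu$. So $\Ex\,p^{-2X}\le p^{-22}+p^{-2b}/\nu\le2p^{-22}$. The two sampled pairs therefore coincide with probability at most $72p^{-22}/\nu^2$. This probability is the squared $\ell_2$ norm of the law of $(u_1,u_2)$, and Cauchy--Schwarz finishes the proof.
\end{proof}

Let $V_1,\dots,V_k$ be disjoint sets of $\nu$ vertices, with one input bit for each pair of vertices in different parts. In the \emph{null} distribution each pair is an edge independently with probability $q$. In the \emph{planted} distribution we also choose a uniform $z\in V_1\times\dots\times V_k$ and add a clique on $z_1,\dots,z_k$. The classical query complexity of planted clique was studied in \cite{rs}.

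\begin{lemma}[Planted clique]\label{lem:planted}
Let $k\ge2$ and $0<q<1$. If a quantum algorithm makes $T\le(q/k)^{250}\nu^2$ queries, then its acceptance probabilities under the two distributions differ by at most $1/10$.
\end{lemma}
\begin{proof}
Put $\theta=q/k$, so that $2$, $k$ and $1/q$ are all at most $1/\theta$. We may assume $T\ge1$, and then $\nu\ge\theta^{-125}\ge2^{125}$. Let $j$ be the largest integer with $\theta^{8j}\ge1/\nu$. Then
\begin{equation}\label{eq:param}
j\ge15,\qquad 4j\le\tfrac12\log\nu\le\nu^{1/12},\qquad q^{4j}\ge\nu^{-1/2},\qquad \theta^{53j}\ge\nu^{-7},\qquad T\le\theta^{-16j}.
\end{equation}
Let $K$ be the set of pairs from $[k]$. Given $z$, identify $ab\in K$ with the bit $z_az_b$, and take all $\xi_e=1$. Our operators then depend on $z$, and we use the norm $\|\cdot\|_*=(\Ex_z\|\cdot\|^2)^{1/2}$.

\begin{claim}\label{cl:key}
Let $M\subseteq K$ be a matching of size $i$, where $1\le i\le j$. Let $B\subseteq K\setminus M$ have a vertex cover of size at most $2j$. Then $\|\sD_M\sF_B\psi_t\|_*\le\theta^{25i}$ for all $t\le T$.
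\end{claim}

\noindent\textit{Proof of Claim~\ref{cl:key}.}
Let $y$ be the part of the input outside the blocks $V_a\times V_b$ with $ab\in M$. Put $L_y(z)=\prod_{ab\in B}(y_{z_az_b}/q)$ and $M(z)=\{z_az_b:ab\in M\}$. For every $\phi$ we have $\|\sF_B\phi\|^2=\Ex_x[L_y(z)|\phi(x)|^2]$. For each fixed $y$, the state $\psi_t$ is a unit vector of degree at most $T$ in the remaining bits. Applying \eqref{eq:parseval} to those bits gives
\begin{equation}\label{eq:classical}
\|\sD_M\sF_B\psi_t\|_*^2\le q^{-i}\;\Ex_y\max_{|S|\le T}\Ex_z\big[L_y(z)\,\one[M(z)\subseteq S]\big].
\end{equation}

Call $y$ \emph{good} if, for every $a$, every set $U$ of at most $4j$ vertices from the parts $V_b$ with $ab\in B$ has $(1\pm1/k)\nu q^{|U|}$ common neighbors in $V_a$. There are at most $\nu^{8j}\le\nu^{\log\nu}$ choices of $(a,U)$. Each mean is at least $\sqrt\nu$, and $L_y(z)\le\nu^{k^2}$ always. By the Chernoff bound, the $y$ that are not good contribute at most
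\[2\nu^{k^2+\log\nu}\exp\big(-\sqrt\nu/(3k^2)\big)\le\nu^{-7}\]
to the expectation in \eqref{eq:classical}. Here we used $k\le\nu^{1/125}$ and $\nu\ge2^{125}$.

Fix a good $y$ and a set $S$ with $|S|\le T$. Order $[k]$ by listing the ends of $M$ pair by pair, then the rest of the vertex cover, then all other indices. Each index has at most $4j$ earlier neighbors in $B$. Generate $z$ in this order, choosing $z_a$ uniformly among the common neighbors in $V_a$ of the earlier $z_b$ with $ab\in B$. Every $z$ with $L_y(z)\neq0$ is generated with probability at least $(1+1/k)^{-k}\nu^{-k}q^{-|B|}$. So the inner expectation in \eqref{eq:classical} is at most $3\Pr[\mathcal E_i]$, where $\mathcal E_l$ is the event that this process puts the first $l$ pairs of $M(z)$ in $S$.

We show by induction that $\Pr[\mathcal E_l]\le\theta^{53l}$ for $0\le l\le i$. In passing from $l$ to $l+1$ we may assume $\Pr[\mathcal E_l]>\theta^{53(l+1)}\ge\nu^{-7}$. Condition on $\mathcal E_l$, and let $U_1,U_2$ be the sets of earlier vertices to which the two ends of the next pair must be adjacent. These two ends are chosen independently, because $B\cap M=\emptyset$. We check Lemma~\ref{lem:spread} with $p=q$ and $b=2j$. Hypothesis (a) holds because $y$ is good. Before conditioning, each earlier vertex was drawn from at least $\nu q^{2j}/2\ge\nu^{3/4}/2$ candidates. So $12$ given vertices all appear with conditional probability at most
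\[\nu^7(2\nu^{-3/4})^{12}=2^{12}\nu^{-2}\le1/(\nu(2j)^{12}),\]
which is (b). Hence $\Pr[\mathcal E_{l+1}\mid\mathcal E_l]\le9q^{-11}\theta^{125}\le\theta^{53}$, and the induction is complete.

The right side of \eqref{eq:classical} is thus at most $q^{-i}(3\theta^{53i}+\nu^{-7})\le4\theta^{52i}\le\theta^{50i}$. \hfill$\Box$

\medskip
We now choose $\mathcal L$. Given $A\subseteq K$, scan $K$ in a fixed order. Inspect a pair only if it is disjoint from all pairs accepted so far, accept it if it lies in $A$, and stop once $j$ pairs are accepted. Let $\mu(A)$ be the accepted matching, and let $\mathcal L=\{A:|\mu(A)|<j\}$.

The sets $A$ with a given outcome $\mu(A)=M$ form a subcube. The pairs of $M$ are forced in, the rejected pairs are forced out, and the uninspected pairs are free. If $|M|<j$, every free pair meets the vertex set $V(M)$ of $M$. In general, if a subcube has $Y$ forced in, $B$ free and $Z$ forced out, then the sum of $\sD_A\sE_{(Y\cup B\cup Z)\setminus A}$ over the subcube is $\sD_Y\sF_B\sE_Z$.

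There are at most $k^{2i}$ matchings of size at most $i$, and only $A=\emptyset$ has $\mu(A)=\emptyset$. So Claim~\ref{cl:key} gives
\begin{equation}\label{eq:one}
\|\Pi\psi_T-\sE_K\psi_T\|_*\le\sum_{i\ge1}k^{2i}\theta^{25i}\le2\theta^{23}.
\end{equation}

Next, the coefficient of $A$ in $\Lambda_e$ equals
\[\sum_{|M|<j,\ |M'|=j}\Big(\one[\mu(A)=M,\ \mu(A+e)=M']-\one[\mu(A)=M',\ \mu(A+e)=M]\Big).\]
Each of these at most $2k^{4j}$ conditions is either unsatisfiable or defines a subcube of subsets of $K\setminus\{e\}$. In that subcube $(M\cup M')\setminus\{e\}$ is forced in, and all free pairs meet $V(M)$. Put $M_0=M'\setminus\{e\}$, and expand $\sD=\sF-\sE$ on the forced-in pairs outside $M_0$. This gives at most $2^j$ terms $\pm\sD_{M_0}\sF_B\sE_Z$, with $|M_0|\ge j-1$ and $B$ covered by $V(M)$. Lemma~\ref{lem:trunc}, Claim~\ref{cl:key} and \eqref{eq:param} now yield
\begin{equation}\label{eq:two}
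\|\sF_K\psi_T-\Pi\psi_T\|_*\le Tk^2\cdot2k^{4j}\cdot2^j\cdot\theta^{25(j-1)}\le\theta^{4j-28}\le\theta^{32}.
\end{equation}

Finally, a set of at most $T$ bits meets the planted clique with probability at most $T/\nu^2$. By Parseval's identity, $\|\sE_K\psi_T-\psi_T\|_*\le\sqrt T/\nu\le\theta^{125}$. Together with \eqref{eq:one} and \eqref{eq:two}, this gives $\|\sF_K\psi_T-\psi_T\|_*\le1/100$. The acceptance probabilities differ by at most twice this distance.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main}.}
Take $\nu=\lfloor n/k\rfloor\ge n/(2k)$ and $q=n^{-4/d}$, and pad the input with isolated vertices. A planted input contains $K_k$, and hence $H$. Let $J$ be a subgraph of $H$ with minimum degree $d$, on $v\ge2$ vertices. A null input contains $J$ with probability at most $n^vq^{vd/2}=n^{-v}\le1/4$. So an algorithm for $f_H$ accepts with probability at least $2/3$ in the planted case and at most $1/2$ in the null case. By Lemma~\ref{lem:planted}, it makes more than $(q/k)^{250}\nu^2$ queries. \hfill$\Box$

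\subsection*{Proof of Corollary~\ref{cor:fixed}.}
(1) The degeneracy of $K_k$ is $k-1$. The upper bound is from \cite{lms,zhu}.

\noindent(2) The lower bound is Theorem~\ref{thm:main}. By \cite{aks}, an $H$-free graph has at most $m=O(n^{2-1/(4d)})$ edges. Repeated Grover search lists all edges, or finds $m+1$ of them, with $O(n\sqrt m)$ queries (cf.\ \cite{ck}).

\noindent(3) A graph of chromatic number at least $\chi_H$ has degeneracy at least $\chi_H-1$, which settles $f_H$. The same applies to each of the finitely many homomorphic images of the non-isolated part of $H$. So for $q=n^{-4/(\chi_H-1)}$ a null input contains one of them with probability $o(1)$, and Lemma~\ref{lem:planted} applies to $f_{[H]}$ as well. \hfill$\Box$

\section{Subgraph Isomorphism for Almost All Patterns}\label{sec:random}

A random pattern is so rigid that we can pin all but a few of its vertices in place. Put $k=\lceil\log^2n\rceil$.

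\begin{lemma}\label{lem:rigid}
With probability $1-o(1)$, a uniformly random graph $H$ on $[n]$ has these properties.
\begin{itemize}
\item[(i)] For all vertices $u,y,v$ with $u\notin\{y,v\}$, at least $n/10$ vertices are adjacent to $u$ and to neither $y$ nor $v$.
\item[(ii)] If $|W|\ge n/2$ and an injection $\sigma:W\to[n]$ maps non-edges to non-edges, then $\sigma$ moves fewer than $n/100$ vertices.
\item[(iii)] For all distinct $v_1,\dots,v_k,z_1,\dots,z_k$, there are at least $k^2/50$ pairs $a<b$ such that $v_av_b$ is an edge while $z_az_b$, $v_az_b$ and $z_av_b$ are not.
\end{itemize}
\end{lemma}
\begin{proof}
Properties (i) and (iii) follow from the Chernoff bound. In (iii) the mean is $\binom k2/16$, so each of the at most $n^{2k}$ tuples fails with probability $2^{-\Omega(k^2)}$.

For (ii), an injection that moves $n/100$ vertices moves $\Omega(n^2)$ pairs. We can choose a third of those pairs so that they and their images are all distinct. Each chosen pair satisfies the requirement independently with probability $3/4$. There are at most $2^nn^n$ choices of $(W,\sigma)$, so a union bound applies.
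\end{proof}

\subsection*{Proof of Theorem~\ref{thm:random}.}
Let $H$ be as in Lemma~\ref{lem:rigid}, and fix a vertex $w$. By (i) we can choose a set $\Sigma=\{v_1,\dots,v_k\}$ of neighbors of $w$, and disjoint sets $V_1,\dots,V_k$ of non-neighbors other than $w$, each of size $\nu=\lfloor n/(100k)\rfloor$. Let $W$ be the set of all remaining vertices. Then $w\in W$ and $|W|\ge0.98n$.

For a $k$-partite graph $x$ on $V_1,\dots,V_k$, let $G(x)$ consist of
\begin{itemize}
\item the edges of $H$ that avoid $\Sigma$;
\item all pairs that meet $\Sigma$ and avoid $w$;
\item for each $a$, all pairs joining $V_a$ to an $H$-neighbor of $v_a$;
\item the edges of $x$.
\end{itemize}
If $x$ has a clique $z_1,\dots,z_k$ with $z_a\in V_a$, then exchanging $v_a$ with $z_a$ for every $a$ embeds $H$ in $G(x)$.

Conversely, suppose that $H$ embeds in $G(x)$, and let $\sigma(y)$ be the vertex of $H$ placed at $y$. The graphs $G(x)$ and $H$ agree on $W$. So by (ii), $\sigma$ fixes at least $0.97n$ vertices of $W$. The $G(x)$-neighbors in $W$ of a vertex $y\in W$ are $H$-neighbors of $y$. Those of a vertex $y\in V_a$ are $H$-neighbors of $y$ or of $v_a$. Hence (i) forces $\sigma(y)=y$ on $W$ and $\sigma(y)\in\{y,v_a\}$ on $V_a$.

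In particular $\sigma(w)=w$. Since $G(x)$ has no edge from $w$ to $\Sigma$, no $v_a$ is placed in $\Sigma$. So each $v_a$ is placed at some $z_a\in V_a$, and $x$ must contain $z_az_b$ for all the pairs counted in (iii). For a null input with $q=1/2$, this happens for some $z$ with probability at most $\nu^k2^{-k^2/50}=o(1)$.

Lemma~\ref{lem:planted} now gives $Q(f_H)>(2k)^{-250}\nu^2=n^2/(\log n)^{O(1)}$. \hfill$\Box$

\section{Subgraph Isomorphism for Large Cliques}\label{sec:clique}

To remove the logarithmic losses, we build a function of linear quantum query complexity whose certificates are induced matchings. We view a graph $\Gamma$ on $[s]$ as its set of ordered adjacent pairs. An \emph{induced matching} is a collection of vertex-disjoint pairs of $\Gamma$ with no edge between different pairs.

\begin{lemma}\label{lem:base}
Let $s$ be large and $w=2\lfloor(\log s)/200\rfloor$. There are a graph $\Gamma$ on $[s]$ with independence number at most $3\log s$, and a function $h:\{0,1\}^\Gamma\to\{0,1\}$ with $Q(h)=\Omega(s^2)$, such that $h$ is an OR of at most $s^{10.01}$ terms, each the AND of an induced matching of size $w/2$.
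\end{lemma}
\begin{proof}
By Chernoff and union bounds, a uniformly random $\Gamma$ has, with probability $1-o(1)$, the required independence number and two further properties. First, every set of at most $4w$ vertices is typical for $[s]$ in the complement of $\Gamma$, with $p=1/2$. Second, every set $W$ of at least $s^{0.9}$ vertices spans at least $|W|^2/4$ pairs of $\Gamma$. Fix such a $\Gamma$.

Fix a positive constant $\varepsilon\le1/2500$ so small that $2\varepsilon w$ is below the degree bound of Lemma~\ref{lem:paturi}, and put $j=\lfloor\varepsilon w\rfloor$. Since $j=\Theta(\log s)$, there is a constant $0<\delta<1$ such that $\eta=36\cdot2^{11}\sqrt\delta$ satisfies $\eta^j\le s^{-5}$.

Generate an induced matching $(e_1,\dots,e_w)$ by choosing each $e_i$ uniformly from $\Gamma\cap W^2$, where $W$ is the set of unused vertices adjacent to no earlier vertex. Always $|W|\ge s^{0.9}$, so the conditional law of $e_i$ is at most $4$ times the uniform law on $W^2$. We claim that
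\begin{equation}\label{eq:sampler}
\Pr[e_i\in S\text{ for all }i\in I]\le s^{-5}\qquad\text{whenever }|I|=j\text{ and }|S|\le\delta s^2 .
\end{equation}
Suppose not. For $i\in I$, condition on $e_l\in S$ for all $l\in I$ with $l<i$, an event of probability above $s^{-5}$. Then $12$ given vertices all appear before step $i$ with probability at most $s^5(2w)^{12}(4s^{-0.9})^{12}\le1/(s(2w)^{12})$. Apply Lemma~\ref{lem:spread} to the complement of $\Gamma$, with $b=2w$ and with $U_1=U_2$ the set of earlier vertices. It shows that $e_i\in S$ has conditional probability at most $\eta$. Multiplying over $i\in I$ gives \eqref{eq:sampler}, a contradiction.

Sample a list of $s^{10}$ such matchings independently. For fixed $I$ and $S$ as in \eqref{eq:sampler}, the probability that more than $2s^5$ of them satisfy the event there is at most $\exp(-s^5/3)$. There are at most $2^{w+s^2}$ choices of $(I,S)$. Also, two samples share more than $w/4$ pairs with probability at most $2^w(4ws^{-1.8})^{w/4}=s^{-\omega(1)}$. So we can fix a list in which any two members share at most $w/4$ pairs, and whose uniformly random member $C$ satisfies \eqref{eq:sampler} with the bound $2s^{-5}$.

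Let $h(x)=1$ when some member of the list has at least $w/2$ ones. This is an OR of at most $s^{10}2^w\le s^{10.01}$ terms of the required form.

Suppose that $T\le\delta s^2$ quantum queries suffice for $h$. Draw $x$ with bias $q=2^{-5000}$, and overwrite the bits of a uniform member $C$ with $\xi\in\{0,1\}^w$. Some other member has $w/2$ ones with probability at most $s^{10}2^wq^{w/4}=o(1)$. So the acceptance probability $a(\xi)$ is within $1/3+o(1)$ of $\one[\sum_i\xi_i\ge w/2]$.

Apply Lemma~\ref{lem:trunc} with $\mathcal L$ the family of sets of size at most $j$. Only sets of size exactly $j$ occur in $\Lambda_e$. By \eqref{eq:parseval}, for every $\xi$,
\[\big(\Ex_C\|\sF_C\psi_T-\Pi\psi_T\|^2\big)^{1/2}\le2Tw\cdot2^w\cdot q^{-j/2}\sqrt{2s^{-5}}=o(1),\]
because $q^{-j/2}\le2^w\le s^{0.01}$. Thus $a(\xi)$ is within $o(1)$ of $\Ex_C\|P_{\rm acc}\Pi\psi_T\|^2$, where $P_{\rm acc}$ is the accepting projection. By \eqref{eq:D}, the latter is a polynomial in $\xi$ of degree at most $2j$. This contradicts Lemma~\ref{lem:paturi}.
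\end{proof}

\subsection*{Proof of Theorem~\ref{thm:clique}.}
Only the lower bound needs proof. Put $s=\lfloor(n/6)^{1/11}\rfloor$, and let $g$ be the $11$-fold composition of the function $h$ of Lemma~\ref{lem:base}. By Lemma~\ref{lem:comp}, $Q(g)=\Omega(s^{22})=\Omega(n^2)$. We reduce $g$ to clique detection.

Let $A$ and $B$ be two copies of $[s]^{11}$. The bits of $g$ are indexed by $\Gamma^{11}$, the set of $(a,b)\in A\times B$ with $(a_l,b_l)\in\Gamma$ for all $l$. A \emph{certificate} is obtained by choosing a term of $h$ at the root, then a term at each of the $w/2$ selected children, and so on. It is a set of $u=(w/2)^{11}$ bits, and $g(x)=1$ exactly when some certificate is all ones. Write $X\subseteq A$ and $Y\subseteq B$ for the two sides of a certificate.

Consider two pairs $(a,b)$ and $(a',b')$ of a certificate. At the first level where they differ, they use different pairs of one induced matching. Hence $a\ne a'$, $b\ne b'$ and $(a,b')\notin\Gamma^{11}$. So $|X|=|Y|=u$, and the certificate equals $(X\times Y)\cap\Gamma^{11}$.

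Join two vertices of $A$ if their entries are non-adjacent in $\Gamma$ at the first level where they differ, and do the same in $B$. Then $X$ and $Y$ are always cliques. Join $a\in A$ to $b\in B$ if $(a,b)\notin\Gamma^{11}$ or $x_{ab}=1$. Thus $X\cup Y$ is a clique exactly when the certificate is all ones. Every clique in $A\cup B$ has fewer than $L=\lfloor2(3\log s)^{11}\rfloor+1$ vertices.

It remains to force a large clique to come from a certificate. Number each of $A$ and $B$ by $[s^{11}]$, and let $\mathcal P$ be the first $\lceil11u\log s\rceil$ primes. If $a\notin X$, then some $p\in\mathcal P$ does not divide $\prod_{a'\in X}(a-a')$, and likewise for $Y$. Take a circuit that reads the choices defining a certificate, treating an invalid index as the first term. For each side, each $p\in\mathcal P$ and each residue modulo $p$, it outputs whether that side of the certificate contains a vertex with that residue. Allow arbitrary gates of fan-in at most $\lceil10.01\log s\rceil$. One gate can then look up any bit of a term from its index, so $\gamma=(\log n)^{O(1)}$ gates suffice.

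We encode the circuit by the usual consistency graph \cite{fglss}. For each gate and each assignment to its input wires, which also determines its output wire, add a clique of $L$ vertices. Join vertices of different gates if they agree on all common wires. Join $a\in A$ to every gate vertex, except those that assign $0$ to an output $(A,p,a\bmod p)$. Do the same for $B$.

Put $k_0=L\gamma+2u$. A clique of size $k_0$ must contain a vertex of every gate, so it describes an evaluation of the circuit, and hence a certificate. Its vertices in $A\cup B$ lie in $X\cup Y$, and by counting they fill $X\cup Y$. So $g(x)=1$. Conversely, an all-ones certificate gives a clique of size $k_0$.

The graph has $2s^{11}+s^{10.01}(\log n)^{O(1)}\le n/2$ vertices, and $k_0=(\log n)^{O(1)}$. For $k_0\le k\le n/2$, add $k-k_0$ universal vertices and then pad with isolated vertices. \hfill$\Box$

\section{Subgraph Isomorphism in the Randomized Setting}\label{sec:rand}

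We prove two lemmas, for small and for large $\alpha_H$. Throughout, $n$ is large.

For $m\le n$, let $J_m$ be an $m$-vertex induced subgraph of $H$ with the fewest edges. Let $\ell_m$ be its number of edges and $\Delta_m$ its maximum degree. Deleting a vertex of maximum degree shows that
\begin{equation}\label{eq:peel}
\ell_{m-1}\le\ell_m-\Delta_m .
\end{equation}

\begin{lemma}\label{lem:hide}
Suppose that $m\ge n/2$ and $\ell_m\ge1$, and put $r=\min\{1,\,8m\ln n/\ell_m\}$. Then
\[R(f_H)=\Omega\left(\frac{m\,\ell_m}{r\,\Delta_m^2}\right).\]
\end{lemma}
\begin{proof}
Drop the subscript $m$ and put $\kappa=\ell/\Delta$, so $1\le\kappa\le m/2$. Make $n-m$ vertices of the input universal. The resulting restriction $g$ of $f_H$ asks whether a graph on $[m]$ contains a copy of some $m$-vertex induced subgraph of $H$. There are at most $n^m$ possible copies, each with at least $\ell$ edges. Take a $T$-query algorithm for $g$ that never repeats a query.

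Assign each edge of $J$ to one of its ends, its \emph{owner}. Go through the vertices of $J$ and close a group whenever it owns at least $\Delta$ edges. This splits the edges of $J$ into at most $\kappa+1\le2\kappa$ \emph{blocks}, each with at most $2\Delta$ edges. Different blocks have disjoint sets of owners.

Choose a uniform bijection $\sigma:[m]\to V(J)$. Independently, let $N$ contain each pair from $[m]$ with probability $r$. For a set $Z$ of blocks, call a pair $uv$ \emph{planted} if $\sigma(u)\sigma(v)$ is an edge in a block of $Z$. Call it \emph{special} if it is planted and lies in $N$. Let $G_Z$ consist of the special pairs and all pairs outside $N$. If $Z$ contains every block, then $g(G_Z)=1$. Let $Z^*=Z^*(\sigma,N)$ be an inclusion-minimal set with $g(G_{Z^*})=1$.

In a run on $G_Z$, a query is a \emph{discovery} if its pair is special and has an end that lies in no previously queried special pair. Put $X=\lceil\kappa/48\rceil$.

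\begin{claim}\label{cl:many}
With probability at least $1/10$, the run on $G_{Z^*}$ makes at least $X$ discoveries.
\end{claim}
\noindent\textit{Proof of Claim~\ref{cl:many}.}
Fix $\sigma$ and a set $Z$ with $|Z|\le\kappa/4$. At most $\ell/2$ pairs are planted. So a given copy lies in $G_Z$ with probability at most $(1-r)^{\ell/2}\le n^{-4m}$. A union bound over at most $n^m$ copies and $2^m$ sets shows that $|Z^*|>\kappa/4$ with probability at least $1/2$.

Fix $\sigma$ and $N$ for which this holds. By minimality, deleting the special pairs of any one block of $Z^*$ changes $g$. By Lemma~\ref{lem:block}, the expected fraction of blocks of $Z^*$ in which a special pair is queried is at least $1/3$. So this fraction is at least $1/6$ with probability at least $1/5$. In that case the queried special pairs have more than $\kappa/24$ distinct ends, because their owners in different blocks are distinct. Each discovery contributes at most two new ends. \hfill$\Box$

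\begin{claim}\label{cl:few}
For each fixed $Z$, the run on $G_Z$ makes at least $X$ discoveries with probability at most $\binom TX(2r\Delta/m)^X$.
\end{claim}
\noindent\textit{Proof of Claim~\ref{cl:few}.}
Fix the coins of the algorithm, and let $J_Z$ be the union of the blocks in $Z$. For times $t_1<\dots<t_X\le T$ and indices $a_1,\dots,a_X\in[\Delta]$, consider the following simulation. It keeps a set of \emph{exposed} vertices, initially empty, whose labels under $\sigma$ it has read. Let $uv$ be the current query.
\begin{itemize}
\item At a time other than the $t_i$, it reads whether $uv\in N$. If both ends are exposed, it answers as $G_Z$ does. Otherwise it answers ``edge'' exactly when $uv\notin N$.
\item At time $t_i$, it fails if both ends are exposed. Otherwise it names the ends by a fixed rule so that $v$ is not exposed. It reads $\sigma(u)$, then $\sigma(v)$, then whether $uv\in N$. It fails unless $uv\in N$ and $\sigma(v)$ is the $a_i$-th neighbor of $\sigma(u)$ in $J_Z$. If it does not fail, it exposes both ends and answers ``edge''.
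\end{itemize}
The simulation succeeds if it passes all $X$ tests. At each test the membership of $uv$ in $N$ is unread, and at most $2X-1\le m/2$ labels are read before $\sigma(v)$. So each test is passed with conditional probability at most $2r/m$.

If the true run makes $X$ discoveries, give the simulation the times and indices of the first $X$. It then reproduces the true run and succeeds, because any other query in this period with an unexposed end is not special. A union bound over the $\binom TX\Delta^X$ choices proves the claim. \hfill$\Box$

\medskip
There are at most $2^{2\kappa}\le2^{96X}$ sets $Z$. The two claims and a union bound over $Z$ give
\[\frac1{10}\le2^{96X}\binom TX\Big(\frac{2r\Delta}m\Big)^X\le\Big(\frac{6\cdot2^{96}\,Tr\Delta}{mX}\Big)^X .\]
Hence $T=\Omega(mX/(r\Delta))=\Omega(m\ell/(r\Delta^2))$.
\end{proof}

The second lemma uses star and tribe restrictions, in the manner of \cite{groger,kp}.

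\begin{lemma}\label{lem:large}
If $\alpha_H\ge0.9n$, then $R(f_H)=\Omega(n^2)$.
\end{lemma}
\begin{proof}
Let $I$ be a maximum independent set and $C$ its complement, so $1\le|C|\le0.1n$.

{\sf Case 1:} some $v\in C$ has $D\le0.7n$ neighbors in $I$.

Start from the graph whose non-edges are all the pairs inside a set $B$ of $\alpha_H+1$ vertices. It does not contain $H$. Extend it to a maximal $H$-free graph. No vertex of $B$ has $D$ neighbors in $B$, for otherwise we could embed $H$ with $I\cup\{v\}$ placed on $B$. So there are at least $0.9n\cdot0.2n/2$ non-edges. Adding any one of them changes $f_H$, and Lemma~\ref{lem:block} applies.

{\sf Case 2:} every $v\in C$ has more than $0.7n$ neighbors in $I$.

Put $b=\lceil n/2\rceil$. Every independent set $I'$ of size $b$ lies inside $I$, and every $v\in C$ has at least $0.2n$ neighbors in $I'$. Let $D\ge0.2n$ be the least such number of neighbors over all $v$ and $I'$.

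Restrict the input so that a set $B$ of $b$ vertices is independent, its complement $A$ is a clique, and $|C|-1$ vertices of $A$ are universal. We claim that $H$ is present exactly when one of the other vertices of $A$, of which there are at least $0.4n$, has at least $D$ neighbors in $B$.

Indeed, any embedding places a subset of $I$ on $B$, so it places some vertex of $C$ on one of those other vertices. Conversely, suppose that one of them, $a$, has $D$ neighbors in $B$, and take $v$ and $I'$ attaining $D$. Place $v$ at $a$, and $I'$ on $B$ so that neighbors of $v$ go to neighbors of $a$. Place the rest of $C$ on the universal vertices, and the rest of $I$ on the rest of $A$.

Now keep only $D$ of the pairs from each such vertex to $B$ free, and set the others to $0$. What remains is an OR of at least $0.4n$ ANDs on disjoint sets of $D$ bits. Lemma~\ref{lem:tribes} applies.
\end{proof}

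\subsection*{Proof of Theorem~\ref{thm:rand}.}
By Lemma~\ref{lem:large} we may assume $\alpha_H<0.9n$. Then $\ell_m\ge1$ for all $m\ge m_0=\lceil0.9n\rceil$.

Some $m>m_0$ has $\Delta_m\le30\ell_m(\ln n)/n$. Otherwise \eqref{eq:peel} would give
\[\ell_{m_0}\le n^2\exp\big(-30(n-m_0)(\ln n)/n\big)<1.\]
For this $m$, Lemma~\ref{lem:hide} with $r\le8m\ln n/\ell_m$ gives
\[R(f_H)=\Omega\left(\frac{\ell_m^2}{\Delta_m^2\log n}\right)=\Omega\left(\frac{n^2}{\log^3n}\right).\]

Inequality \eqref{eq:peel} also gives $\sqrt{\ell_m}-\sqrt{\ell_{m-1}}\ge\Delta_m/(2\sqrt{\ell_m})$. Summing over $m>m_0$, we find an $m$ with $\Delta_m^2/\ell_m=O(\ell_n/n^2)$. For this $m$, Lemma~\ref{lem:hide} with $r\le1$ gives $R(f_H)=\Omega(n^3/\ell_n)=\Omega(n^2/d_{avg}(H))$. \hfill$\Box$

\section{Conclusion \& Open Ends}\label{sec:open}
For fixed cliques and fixed bipartite patterns, the quantum saving in the exponent is now known up to a constant factor. The quantum speedup is at most constant for large cliques, and at most polylogarithmic for almost every pattern. Our proofs fall short of the following statements.

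\begin{question}
Is $R(f_H)=\Omega(n^2)$ for every $H$?
\end{question}
Two of the three logarithms in Theorem~\ref{thm:rand} come from uneven degrees. For regular $H$, Lemma~\ref{lem:hide} with $m=n$ already gives $\Omega(n^2/\log n)$.

\begin{question}
Can the dependence on $k$ in Theorem~\ref{thm:main} be removed for all $k\le n/2$?
\end{question}
Some restriction on $k$ is needed, since $Q(f_{K_n})=O(n)$.

\begin{question}
Is $Q(f_H)=\Omega(n^2)$ for almost every $H$?
\end{question}

\end{document}
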